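\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\bA}{\mathbb A}
\newcommand{\bF}{\mathbb F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Cl}{\mathrm{Cl}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Rem}{Rem}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cov}{Cov}

\title{Cyclic cohomology pairings under twisting, for arbitrary discrete groups}
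\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how the pairing between cyclic cohomology and the $K$-theory of a group graded Banach algebra changes when the product is twisted by $e^{it\omega_0}$, for any discrete group and any real $2$-cocycle $\omega_0$. The answer is a polynomial in $t$, obtained by evaluating $e^{it[\omega_0]}$ on a finitely supported group homology class. We construct this class by localizing the Chern character on the loop space of the group. It also shows that the Bost assembly map is always rationally injective.
\end{abstract}

\maketitle

\section*{Introduction}

A real $2$-cocycle $\omega_0$ on a discrete group $G$ deforms any $G$-graded algebra $A$ into a family $A_t$, in which the product of elements of degrees $g$ and $h$ acquires the factor $e^{it\omega_0(g,h)}$. The group algebra of $\Z^2$ gives the noncommutative tori, where the trace of a continuous family of projections is an affine function of $t$ \cite{Ell}. Mathai \cite{Mat} computed the canonical trace for other groups by index theory, under hypotheses of Baum--Connes type.

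Using Getzler's Gauss--Manin connection \cite{Get} and its computation in \cite{Yam}, Chakraborty and Yamashita \cite{CY} found the general pattern. A cyclic cocycle $\phi$ supported on the conjugacy class of a torsion element $x$ has a twisted version $\phi^{(t)}$, whose pairings are those of $\phi$ multiplied by the exponential of $[\omega_0]$. Their theorem for $\ell_1$-type completions \cite[Theorem 4.8]{CY} has four hypotheses. The group satisfies the Baum--Connes conjecture with coefficients and its $\ell_1$ analogue, its conjugacy length function grows polynomially, $\omega_0$ grows polynomially, and the exponential makes sense in the cohomology of the centralizer $C_G(x)$.

We aim to (1) prove the formula for $K$-theory classes with none of these hypotheses, and (2) account for the conjugacy classes of infinite order. Let $A$ be an $\ell_1$-graded Banach algebra and $\phi$ a cyclic cocycle of subexponential growth. We construct a homomorphism
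\[
\ch_\phi\colon K_*(A)\to\bigoplus_{[z],\ \ord z<\infty}\ \bigoplus_k H_k(C_G(z);\C)
\]
whose degree zero part gives the pairing with $\phi$. In particular, classes of infinite order contribute nothing, which settles (2). Our main result, Theorem~\ref{thm:main}, says that every continuous family $y_t\in K_*(A_t)$ satisfies
\[
\ch_{\phi^{(t)}}(y_t)=e^{it[\omega_0]}\cap\ch_\phi(y_0),\qquad\text{and so}\qquad
\langle\phi^{(t)},y_t\rangle=\sum_k\frac{(it)^k}{k!}\langle[\omega_0]^k,\ch_\phi(y_0)\rangle .
\]
The sum is finite even when $[\omega_0]$ is not nilpotent. When $\omega_0$ has subexponential growth, its terms are cup product pairings, as in \cite{CY}.

The same homomorphism shows that the Bost assembly map is rationally injective for every countable group. This was known under assumptions on the group, see \cite{Laf}, and for all groups on the classes detected by cohomology of degree at most two \cite{HS}. An algebraic analogue is due to Yu \cite{Yu}.

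Two limits of our results should be stated. They concern $K$-theory classes, whereas \cite{CY} allows arbitrary periodic cycles. Also, the assembly hypothesis serves in \cite{CY} to continue classes over the whole interval and to pass to C$^*$-algebras, and we offer no substitute for it in that role. Every class continues for small $t$, and our formula holds as far as it continues. For reduced C$^*$-algebras the formula is false in general (Remark~\ref{rem:reduced}).

Without a growth condition the twisted product is not differentiable in $t$, so the Gauss--Manin connection is not available. We write the pairing as an integral over step loops in $G$, adapting the formalism of Bismut \cite{Bis} and G\"uneysu--Ludewig \cite{GL}. We then localize the integral to loops which spend most of their time in a ball of fixed radius. There the twisting can be undone by a gauge transformation. The main difficulty is to construct the one-form that performs the localization, because its curvature must have very small Pfaffians.

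The closest precedent for that step is OpenAI's proof of the $\ell_1$-Bass conjecture \cite{O2}, which followed their proof of the Bass conjecture \cite{O1}. Connection forms with small Pfaffians on simplices of timed paths appear in \cite{O2}, as do centers selected from time averages by exponential weights. The exponential bound on the number of paths is a key point of \cite{O1}. Those papers treat traces on untwisted group algebras, at the conjugacy classes where the trace is shown to vanish. We need a form at all classes, including the identity. Our curvature bound comes from a different argument: a covering estimate combined with an average over temperatures, modeled on the relation between mutual information and mean square error \cite{GSV}. No result of \cite{O1,O2} is used, and the $\ell_1$-Bass theorem is a special case of Corollary~\ref{cor:bass}.

Section 1 fixes conventions. Section 2 defines the Chern character on loops, and Section 3 constructs the one-form. These are combined in Section 4 to define $\ch_\phi$. Section 5 proves the twisting formula, and Section 6 treats group algebras.

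\section{Preliminaries}

\subsection{Graded Banach algebras}

A \emph{$G$-graded Banach algebra} is a Banach algebra $A$ which is the $\ell_1$-direct sum of subspaces $A_g$ with $A_gA_h\subset A_{gh}$. Examples are $\ell_1(G)$ and $\ell_1$-crossed products, twisted or not. We adjoin a unit of degree $e$ to obtain $A^+$. Matrices over $A^+$ are normed by $\|a\|=\sum_g\|a_g\|$, using the maximal row sum in each degree.

For a finite symmetric set $S\ni e$, let $|g|$ be the word length on $\langle S\rangle$. Let $A^{S,\delta}$ be the Banach algebra of elements supported on $\langle S\rangle$ with $\sum e^{\delta|g|}\|a_g\|<\infty$. A cyclic $q$-cocycle $\phi$ on the algebraic direct sum of the $A_g$ is \emph{tempered} if it is continuous on $A^{S,\delta}$ for all $S$ and all $\delta>0$. This covers the cocycles of polynomial growth for any length function, hence those on the Schwartz algebras of \cite{CY}. Restricting the total degree $g_0\cdots g_q$ of the arguments to a union of conjugacy classes gives again a tempered cocycle.

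\subsection{The pairing}

Tensor products, commutators and traces are understood in the $\Z/2$-graded sense. We extend $\phi$ by zero to $A^+$ and regard it as a closed graded trace $\int$ on the universal differential algebra $\Omega$ of $A^+$, with $d1=0$. The algebra $\Omega$ inherits the $G$-grading.

For $K_0$, let $\Cl=\C\oplus\C\varepsilon$ with $\varepsilon$ odd, $\varepsilon^2=-1$, and supertrace $a+b\varepsilon\mapsto b$. For $K_1$, let $\Cl=M_2(\C)$ with its standard grading and supertrace. The odd elements of $M_k(A^+)\otimes\Cl$ with square $-1$ are, respectively,
\[
(2p-1)\varepsilon\quad(p^2=p)\qquad\text{and}\qquad\begin{pmatrix}0&-u^{-1}\\u&0\end{pmatrix}.
\]
A \emph{representative} of $y\in K_i(A)$ is a finitely supported odd $J$ with $\|J^2+1\|<1/4$ such that $J(-J^2)^{-1/2}$ gives the class $y$ modulo $K_i(\C)$. Every class has representatives with $\|J^2+1\|$ arbitrarily small. After adding scalar blocks, two representatives of the same class are joined by a piecewise linear path of representatives.

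Let $\tr$ be the product of $\int$, the matrix trace and the supertrace. It vanishes on scalars. We put
\begin{equation}\label{eq:pairing}
\langle\phi,y\rangle=\int_0^\infty\tr\exp\bigl(d(rJ)+r^2J^2\bigr),\qquad d(rJ)=dr\,J+r\,dJ .
\end{equation}
For small $\delta$ the bound on $J^2+1$ persists in $A^{S,\delta}$, so the integrand has Gaussian decay. It is a closed form when $J$ depends on a parameter \cite{Qui}. Hence \eqref{eq:pairing} depends only on $y$, and may be evaluated on $J(-J^2)^{-1/2}$. For $J^2=-1$ its value is $\frac{\Gamma((q+1)/2)}{2\,q!}\tr(J(dJ)^q)$. When $q\equiv i \bmod 2$, this is Connes' pairing \cite{Con} times a nonzero constant depending only on $q$. Otherwise it is zero.

\subsection{Deformation}

Let $\omega_0$ be a real $2$-cocycle with $\omega_0(e,g)=\omega_0(g,e)=0$. The product $a*_tb=e^{it\omega_0(g,h)}ab$, for $a,b$ of degrees $g,h$, defines a graded Banach algebra $A_t$ and a differential algebra $\Omega_t$. A family $y_t\in K_i(A_t)$, indexed by an interval, is \emph{continuous} if near each point a single $J$ represents all the $y_t$. Norm continuous families of idempotents or invertibles have this property, and so do the evaluations of $K$-theory classes of the $\ell_1$-section algebras in \cite{CY}. Since $J*_tJ$ is continuous in $t$, every class extends to a continuous family for small $t$.

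Write $\omega(x,x',x'')=\omega_0(x^{-1}x',x'^{-1}x'')$, extended linearly in each variable. For $g$ of finite order put
\[
\xi(g)=\frac1{\ord g}\sum_{j=1}^{\ord g}\omega_0(g^j,g).
\]
For a finitely supported probability measure $w$ on $G$ we have
\begin{gather}
\omega(w,x,x')+\omega(w,x',x'')=\omega(x,x',x'')+\omega(w,x,x''),\label{eq:coc}\\
\omega(w,x,zx)=\xi(x^{-1}zx)\quad\text{if }zw=w.\label{eq:xi}
\end{gather}
The first is the cocycle identity. In the second, the left side is the average of $\omega(w,z^jx,z^{j+1}x)$ over $j$. By the cocycle identity this average does not depend on $w$, and we may take $w=\delta_x$.

Suppose that $z=gh$ has finite order. Applying \eqref{eq:coc} and \eqref{eq:xi} to $(e,g,z)$ and to $(g,z,zg)$ gives $\omega_0(g,h)+\xi(gh)=\omega_0(h,g)+\xi(hg)$. So if $\phi$ is supported on torsion elements, multiplying $\int$ by $e^{it\xi(g)}$ in degree $g$ gives a closed graded trace on $\Omega_t$. Its character is
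\[
\phi^{(t)}(a_0,\dots,a_q)=e^{it(\omega_0(g_0,g_1)+\dots+\omega_0(g_0\cdots g_{q-1},g_q)+\xi(g_0\cdots g_q))}\phi(a_0,\dots,a_q),
\]
the twisted cocycle of \cite{CY}. It is tempered, since the factor has modulus one.

\subsection{Group cohomology}

Let $FG$ be the vector space spanned by the torsion elements, with $G$ acting by conjugation. Then $H_*(G;FG)=\bigoplus_{[z]}\bigoplus_kH_k(C_G(z);\C)$. Its dual is computed by the $G$-invariant functions $\alpha(z;v_0,\dots,v_k)$, with $z$ of finite order and $v_j\in G$, under the usual coboundary $\delta$ in the $v_j$. Ordinary group cochains, such as $\omega$, are those independent of $z$. We call $\alpha$ \emph{tempered} if $\alpha(z;e,v_1,\dots,v_k)=O(e^{c(|z|+\sum|v_j|)})$ on every $\langle S\rangle$, for every $c>0$.

For a smooth family $w$ of finitely supported probability measures on $G$, put
\[
W_w(\alpha)=\sum\alpha(z;v_0,\dots,v_k)\,w_{v_0}\,dw_{v_1}\cdots dw_{v_k}.
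\]
Since $\sum_v dw_v=0$, we have $dW_w(\alpha)=W_w(\delta\alpha)$. For a cocycle, the sum over $v_1,\dots,v_k$ does not depend on $v_0$. Thus $W_w$ takes cup products of cocycles to exterior products.

\section{Chern character on the loop space}

A \emph{loop} with \emph{holonomy} $z\in G$ is a right continuous step function $\gamma\colon\R\to G$ with $\gamma(s+1)=z\gamma(s)$. Let $\cL$ be the set of all loops. A \emph{cell} is a tuple $\sigma=(x_0,\dots,x_n)$ in $G$. Each point $s_1\le\dots\le s_n\le s_1+1$ determines the loop with holonomy $z=x_nx_0^{-1}$ that jumps from $x_{i-1}$ to $x_i$ at time $s_i$.

A \emph{form on $\cL$} is a family of smooth forms on these parameter domains, compatible with the three operations which do not change the loop:
\begin{itemize}
\item omitting $x_i$ when $s_i=s_{i+1}$;
\item omitting a jump with $x_{i-1}=x_i$;
\item passing to $(x_1,\dots,x_n,zx_1)$ and $(s_2,\dots,s_n,s_1+1)$.
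\end{itemize}
The rotations $\gamma\mapsto\gamma(\cdot-u)$ are generated by $X=\sum_i\partial_i$, where $\partial_i=\partial/\partial s_i$. A form is \emph{invariant} if it is fixed by rotations and by left translations, and \emph{basic} if moreover $\iota_X$ kills it. The operator $d_X=d-\iota_X$ has square zero on invariant forms.

Let $M$ be a manifold of parameters. From now on $d$ is the total differential of $\cL$, $M$ and $\Omega$. A \emph{superconnection} is a pair $(\bA,\zeta)$ of the following kind. The scalar form $\zeta$ on $\cL\times M$ is even and basic. The matrix $\bA=(\bA(x,x'))_{x,x'\in G}$ consists of odd forms on $\cL\times M$ with values in the part of $M_k(\Omega)\otimes\Cl$ of degree $x^{-1}x'$. It is $G$-equivariant, rotation invariant, killed by $\iota_X$, and zero unless $x^{-1}x'$ lies in a fixed finite set. A finitely supported element $J$ is viewed as the matrix $J(x,x')=J_{x^{-1}x'}$.

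Put $\bF=d\bA+\bA^2$ and $L=\bA+ds\,(\bF-\zeta)$. On a cell, let $L_i$ be $L(x_{i-1},x_i)$ with $s=s_i$. For an invariant form $\alpha$ on $\cL$ and a fixed integer $N$, define forms on $M$ by
\[
C_n(\alpha)=\sum_{\sigma,\ x_0=e}\int_{\Delta^n}\tr(L_1\cdots L_n\alpha),\qquad
\Ch(\alpha)=\sum_{n=0}^NC_n(e^\zeta\alpha).
\]
Here $\Delta^n=\{0\le s_1\le\dots\le s_n\le1\}$, and $ds_1\cdots ds_n$ is moved to the left before integrating. The superconnection need only be defined near the support of $\alpha$. Let $\Sigma_n(\alpha)$ be the sum over $i$ of $(-1)^i$ times the expression $C_n(\alpha)$ with $L_i$ replaced by $L^2(x_{i-1},x_i)$.

\begin{lemma}\label{lem:stokes}
We have $d\Ch(\alpha)=\Ch(d_X\alpha)+\Rem(\alpha)$, where
\[
\Rem(\alpha)=C_N(d\zeta\,e^\zeta\alpha)+(-1)^N\Sigma_N(e^\zeta\alpha).
\]
\end{lemma}

\begin{proof}
The Bianchi identity $d\bF=-[\bA,\bF]$ and the formula $L^2=\bA^2-ds\,[\bA,\bF]$ give
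\[
d_XL=-L^2+\zeta+ds\,d\zeta .
\]
We compute $\sum_\sigma\int_{\Delta^n}\tr d_X(L_1\cdots L_n\alpha)$ in two ways.

First use the Leibniz rule. The terms $\zeta$ and $ds\,d\zeta$ are diagonal, so they occur with $x_{i-1}=x_i$, and then no other factor involves $s_i$ or $ds_i$. Thus $\zeta$ contributes nothing. For $ds\,d\zeta$, summing over $i$ lets the extra time run through $[0,1]$. The result is
\[
\Sigma_n(\alpha)+(-1)^{n-1}C_{n-1}(d\zeta\,\alpha)+(-1)^nC_n(d_X\alpha).
\]

Next use Stokes' theorem, noting that $\iota_X$ produces no form of top degree and that $\tr$ kills the differential of $\Omega$. The face $s_i=s_{i+1}$ has sign $(-1)^{i+1}$, and summation over $x_i$ merges $L_iL_{i+1}$ into $L^2$. The face $s_1=0$ of $\sigma$ has sign $-1$. The face $s_n=1$ of $(x_1,\dots,x_n,zx_1)$ has sign $(-1)^{n+1}$ and parametrizes the same loops. As $z\gamma$ is a rotation of $\gamma$, we have $\bA(zx_0,zx_1)=\bA(x_0,x_1)$, so these two faces cancel by the trace property. The result is $-\Sigma_{n-1}(\alpha)+(-1)^ndC_n(\alpha)$.

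Comparing the two, we get
\[
dC_n(\alpha)=C_n(d_X\alpha)-C_{n-1}(d\zeta\,\alpha)+(-1)^n(\Sigma_n+\Sigma_{n-1})(\alpha).
\]
Replace $\alpha$ by $e^\zeta\alpha$ and sum over $n\le N$.
\end{proof}

For $\bA=rJ$ and $\zeta=-r^2$ we have $\Ch(1)=e^{-r^2}\sum_{n\le N}\tr(\bF+r^2)^n/n!$. By dominated convergence,
\begin{equation}\label{eq:unit}
\int_0^{\sqrt T}\Ch(1)\to\langle\phi,y\rangle\qquad(N,T\to\infty).
\end{equation}

\section{Connection forms with small curvature}

In this section $G$ is generated by a finite symmetric set $S\ni e$, and $B_R(v)$ is the ball for the metric $|v^{-1}x|$. Fix $0<\epsilon<1/4$. If the holonomy of $\gamma$ has finite order $o$, put $\nu_\gamma=o^{-1}\int_0^o\delta_{\gamma(s)}\,ds$. We call $\gamma$ \emph{$R$-concentrated} if its holonomy has finite order and $\nu_\gamma(B_R(v))\ge1-\epsilon$ for some $v$.

A cell is \emph{short} if $n\le N$ and $|x_{i-1}^{-1}x_i|\le1$ for all $i$. Our constructions apply to all cells, but all estimates are on short ones, with $\partial_1,\dots,\partial_n$ declared orthonormal. We write $\|\cdot\|_p$ for the Schatten quasinorms. They satisfy H\"older's inequality, and $\|\cdot\|_p^p$ is subadditive for $p\le1$ \cite{McC}. We will choose a large constant $m$, then constants $R$ and $\kappa$, and finally take $N$ large. The letter $C$ denotes constants which depend \emph{only on $|S|$}.

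\subsection{Moving centers}

Put $\beta=2\log(2|S|)$, so that $\sum_ve^{-\beta|v|/2}\le2$. Fix a smooth probability density $\rho\le2$ supported in $[-1/2,1/2]$, and let $\rho_h=h^{-1}\rho(\cdot/h)$. For a loop $\gamma$, let $b_h(s)\in\ell_2(G)$ be the positive unit vector proportional to
\begin{equation}\label{eq:gibbs}
v\mapsto\exp\Bigl(-\frac\beta2\int\rho_h(s-s')\,|v^{-1}\gamma(s')|\,ds'\Bigr).
\end{equation}
Then $b_h$ lies in the real Hilbert space $V_z$ of functions $f\colon\R\to\ell_2(G)$ with $f(s+1)=zf(s)$, normed by $\|f\|^2=\int_0^1|f(s)|^2ds$. The map $\gamma\mapsto b_h$ is smooth on cells, and \emph{equivariant} for rotations and left translations.

From now on $h=1/\lceil N/m\rceil$ and $b=b_h$. The derivative $\partial_i$ of the integral in \eqref{eq:gibbs} is bounded, uniformly in $v$, by the periodization of $\rho_h(s-s_i)$. Hence $|\partial_ib(s)|$ is at most $\beta/2$ times that function, and
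\begin{equation}\label{eq:db}
\int_0^1|\partial_ib(s)|\,ds\le C,\qquad\|\partial_ib\|^2\le CN/m .
\end{equation}
Let $\nabla=d/ds$, a skew-adjoint operator on $V_z$. Let $P$ be the spectral projection of $|\nabla|$ for $(\kappa,\infty)$.

\begin{lemma}\label{lem:conc}
Given $m$, there are $R$ and $\kappa\in(0,1)$, independent of $N$, such that every short loop with $\|Pb\|^2\le\epsilon/7$ is $R$-concentrated.
\end{lemma}

\begin{proof}
Call $s$ good if $[s-h/2,s+h/2]$ contains at most $7m/\epsilon$ jumps. The average number of such jumps is at most $Nh\le m$, so the bad times have measure at most $\epsilon/7$ per period. At a good time,
\[
b(s)(v)^2\le e^{14\beta m/\epsilon}e^{-\beta|v^{-1}\gamma(s)|}.
\]
Choose $R$ so that this forces $b(s)^2$ to have mass at most $1/100$ outside $B_{R/2}(\gamma(s))$. Then $|b(s)-b(s')|\ge1$ whenever $s,s'$ are good and $\gamma(s')\notin B_R(\gamma(s))$.

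Put $n_0=2|B_R|+1$ and $\kappa=\sqrt{\epsilon/7}/n_0$. For $|u|\le n_0$ we have
\[
\|b(\cdot+u)-b\|^2\le4\|Pb\|^2+\kappa^2u^2\le5\epsilon/7 .
\]
So the set of $s\in[0,1]$ with $\gamma(s+u)\notin B_R(\gamma(s))$ has measure at most $\epsilon$. Averaging over $u=1,\dots,n_0$, we find $s$ such that $z^u\gamma(s)\in B_R(\gamma(s))$ for more than $|B_R|$ values of $u$. Thus $z$ has finite order $o<n_0$. Averaging over $u\in[0,o]$ now gives $s$ with $\nu_\gamma(B_R(\gamma(s)))\ge1-\epsilon$.
\end{proof}

\subsection{A covering estimate}

Put $\Lambda_j=2^{j-1}\log m$, for those $j\ge0$ with $\Lambda_j<\log N$. Let $Q_j$ be the spectral projection of $|\nabla|$ for $(Ne^{-2\Lambda_j},Ne^{-\Lambda_j}]$, except that for the last $j$ the left endpoint is replaced by $\kappa$. Let $Q_\infty$ be the projection for $(Nm^{-1/2},\infty)$. Then $P=Q_\infty+\sum_jQ_j$. We put $f_j=|\nabla|^{-1/2}Q_jb$, including $j=\infty$.

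If $f\in V_z$ has spectrum in $[0,a]$, then $\sup_s|f(s)|^2\le\|f\|^2+2\|f\|\|\nabla f\|\le(1+2a)\|f\|^2$. Cut the interval of $Q_j$ into dyadic pieces and apply the Cauchy--Schwarz inequality. This gives
\[
\sup_s\bigl|(|\nabla|^{-1/2}Q_jf)(s)\bigr|^2\le C\Lambda_j\|f\|^2 .
\]
For the last $j$ we use here that $\Lambda_j\ge\frac12\log N\ge1/\kappa$ when $N$ is large. Taking adjoints, we obtain operators $K_j(s)\colon\ell_2(G)\to V_z$ with
\begin{equation}\label{eq:kernel}
f_j=\int_0^1K_j(s)b(s)\,ds,\qquad\|K_j(s)\|^2\le C\Lambda_j .
\end{equation}
Together with \eqref{eq:db}, this yields
\begin{equation}\label{eq:df}
\|df_j\|_2^2\le CN\Lambda_j,\qquad\|df_\infty\|_2^2\le CNm^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:cover}
Fix $j<\infty$ and put $\varrho^2=e^{\Lambda_j/4}/N$. For each $z$, the values of $f_j$ on the simplices $\Delta^n$ of the short cells with $x_0=e$ and $x_n=z$ have a $\varrho$-dense subset of cardinality at most $e^{CN}$.
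\end{lemma}

\begin{proof}
There are at most $(N+1)|S|^N$ cells, so fix one. Divide $[0,1]$ into intervals of length $h$. For a point of $\Delta^n$, record the number $n_l$ of jumps in the $l$-th interval. Then divide that interval into $n_l$ equal parts and record the part containing each jump. There are at most $2^{2N}4^N$ records. Fix one of them and a point having it, and let $b^0$ be the value of $b$ at that point.

Fix a time $s$. At any other point with the same record, the integral in \eqref{eq:gibbs} has changed by a sum $\sum_\iota a_\iota(v)c_\iota$ over the jumps. Here $|a_\iota|\le1$, and $a_\iota$ does not depend on the point. The number $c_\iota$ does not depend on $v$. For a jump in the $l$-th interval or an integer translate of it, $|c_\iota|\le2/n_l$, and $c_\iota=0$ unless that interval meets $[s-h/2,s+h/2]$. So $|c_\iota|\le\bar c_\iota$ for fixed numbers with $\sum\bar c_\iota\le6$. Expanding the exponential gives
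\[
b(s)=\lambda\sum_k\frac{(-\beta/2)^k}{k!}\sum_{\iota_1,\dots,\iota_k}c_{\iota_1}\cdots c_{\iota_k}\,\bigl[a_{\iota_1}\cdots a_{\iota_k}b^0(s)\bigr],\qquad0<\lambda\le e^{3\beta}.
\]
The vectors in brackets do not depend on the point and have norm at most one.

Let $\mathsf g$ be the isonormal Gaussian process on $V_z$, and take suprema over finitely many points with the given record. The expansion shows that $\E\sup|\mathsf g(K_j(s)b(s))|\le e^{6\beta}\|K_j(s)\|$. By \eqref{eq:kernel}, $\E\sup\mathsf g(f_j)\le C\sqrt{\Lambda_j}$. Sudakov's inequality \cite[Theorem 3.18]{LT} says that a finite $\varrho$-separated set $Y$ satisfies $\varrho\sqrt{\log|Y|}\le C\,\E\max_Y\mathsf g$. Hence a maximal $\varrho$-separated set of values has $\log|Y|\le C\Lambda_j/\varrho^2\le CN$.
\end{proof}

\subsection{Reducing the derivative}

The next lemma replaces $f_j$ by a nearby map with a much smaller derivative.

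\begin{lemma}\label{lem:denoise}
For $j<\infty$ there is a smooth equivariant map $F_j$ on $\cL$, with values in the spaces $Q_jV_z$, such that
\[
\bigl\||\nabla|^{1/2}(F_j-f_j)\bigr\|^2\le Ce^{-\Lambda_j/2},\qquad\|dF_j\|_{2/3}^{2/3}\le CN\Lambda_j^{-1/3}.
\]
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda_j$ and $f=f_j$. Let $\cY(z,e)$ be the set from Lemma~\ref{lem:cover} with $0$ adjoined, and put $\cY(z,v)=v\,\cY(v^{-1}zv,e)$.

Given a loop $\gamma$, define a random vector $Y\in Q_jV_z$ as follows. Choose $u\in[0,1]$ uniformly, then $v\in G$ with probability $b_1(u)(v)^2$, then $Y_0\in\cY(z,v)$ uniformly. Put $Y=Y_0(\cdot-u)$. Replacing $(u,v,Y_0)$ by $(u+1,zv,zY_0)$ changes neither the weight nor $Y$, so the law of $Y$ is equivariant in $\gamma$. Let $Z(\tau)$ be the expectation of $e^{-\tau\|Y-f\|^2}$, and let $\E_\tau$ denote expectation after reweighting by this factor and normalizing. Put
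\[
\tau_0=N^2e^{-\Lambda/2},\qquad\tau_1=N^2e^{-\Lambda/4},\qquad F_j=\frac4\Lambda\int_{\tau_0}^{\tau_1}\E_\tau Y\,\frac{d\tau}\tau .
\]

Let $\gamma$ be short. For each $u$, the point $v=\gamma(u)$ has probability at least $e^{-2\beta N}/2$. By Lemma~\ref{lem:cover}, applied to $v^{-1}\gamma(\cdot+u)$, some $Y_0\in\cY(z,v)$ gives $\|Y-f\|\le\varrho$. Since $\tau_1\varrho^2=N$, it follows that
\begin{equation}\label{eq:entropy}
\int_0^{\tau_1}\E_\tau\|Y-f\|^2\,d\tau=-\log Z(\tau_1)\le CN .
\end{equation}
The integrand decreases in $\tau$, because its derivative is minus a variance. So for $\tau\ge\tau_0$,
\begin{equation}\label{eq:mse}
\E_\tau\|Y-f\|^2\le CN/\tau_0=Ce^{\Lambda/2}/N .
\end{equation}
As $|\nabla|\le Ne^{-\Lambda}$ on $Q_jV_z$, this proves the first estimate.

Differentiating the weights, we find
\[
\partial_i\E_\tau Y=2\tau\Cov_\tau(Y)\,\partial_if+\Cov_\tau\bigl(Y,\partial_i\log b_1(u)(v)^2\bigr),
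\]
where $\Cov_\tau(Y)$ is the covariance operator. Thus $dF_j=\mathsf T\,df+E$, with $\mathsf T=\frac8\Lambda\int_{\tau_0}^{\tau_1}\Cov_\tau(Y)\,d\tau$. The operator $\mathsf T$ is positive, and \eqref{eq:entropy} gives $\|\mathsf T\|_1\le CN/\Lambda$. By \eqref{eq:df},
\[
\|\mathsf T\,df\|_{2/3}^{2/3}\le\|\mathsf T\|_1^{2/3}\|df\|_2^{2/3}\le CN\Lambda^{-1/3}.
\]
We also have $|\partial_i\log b_1(u)(v)^2|\le4\beta$. Hence \eqref{eq:mse} gives $\|E\|_2^2\le Ce^{\Lambda/2}\le CN/\Lambda$, using $e^\Lambda\le N$. Since $E$ has rank at most $N$, we get $\|E\|_{2/3}^{2/3}\le N^{2/3}\|E\|_2^{2/3}\le CN\Lambda^{-1/3}$.
\end{proof}

\begin{proposition}\label{prop:theta}
Given $S$ and $\epsilon$, there is $R$ such that for all large $N$ there is an invariant real one-form $\theta=\theta_N$ on $\cL$ with the following properties on short cells.
\begin{enumerate}
\item $\theta(X)\ge0$, and $\theta(X)\ge N$ at every loop that is not $R$-concentrated.
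\item The skew matrix of $d\theta$ satisfies $\|N^{-1}d\theta\|_{1/3}^{1/3}\le\epsilon^2N$.
\item The coefficients of $\theta$ are bounded by a polynomial in $N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $F=f_\infty+\sum_jF_j$. By \eqref{eq:df}, $\|df_\infty\|_{2/3}^{2/3}\le CNm^{-1/6}$. Summing the estimates of Lemma~\ref{lem:denoise} gives
\[
\bigl\||\nabla|^{1/2}F-Pb\bigr\|^2\le Cm^{-1/4},\qquad\|dF\|_{2/3}^{2/3}\le CN(\log m)^{-1/3}.
\]
The operator $\mathsf H=\nabla|\nabla|^{-1}$ on $PV_z$ is skew and orthogonal. Define
\[
\theta=-\frac{28N}\epsilon\langle\mathsf HF,dF\rangle .
\]
Equivariance gives $XF=-\nabla F$, so $\theta(X)=\frac{28N}\epsilon\||\nabla|^{1/2}F\|^2$. The matrix of $d\theta$ is $\pm\frac{56N}\epsilon\,dF^*\mathsf H\,dF$, and $\|dF^*\mathsf H\,dF\|_{1/3}\le\|dF\|_{2/3}^2$.

Choose $m$ so large that $Cm^{-1/4}\le\epsilon/28$ and (2) holds. Then take $R$ and $\kappa$ from Lemma~\ref{lem:conc}. At a loop that is not concentrated we have $\|Pb\|^2>\epsilon/7$, so $\||\nabla|^{1/2}F\|^2\ge\epsilon/28$. This is (1). Finally, (3) follows from $\|F\|\le2\kappa^{-1/2}$ and the bound on $dF$.
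\end{proof}

\section{Localization}

\subsection{Estimates}\label{sec:est}

Return to an arbitrary $G$, and fix a tempered cocycle $\phi$ and a representative $J$. We make the following choices:
\begin{itemize}
\item a finite set $S_0\supset\{e\}\cup\supp J$, and a finite symmetric set $S\supset S_0^3$;
\item a function $\fm$ on $S$ with $\fm(g)>\|(J^2+1)_g\|$ and $\sum\fm\le1/2$, extended by zero;
\item a constant $K$ with $K\fm\ge(2+\|J\|)^2$ on $S$;
\item a number $\epsilon>0$ with $2\epsilon+\epsilon K+2\sqrt{2\epsilon K}\le1/(100K)$.
\end{itemize}
Put $T=N/(20K)$. Only loops in $\langle S\rangle$ will occur. Let $R$ and $\theta$ be given by Proposition~\ref{prop:theta} for that group.

Take a smooth $\varphi\colon\R\to[0,1]$ equal to $0$ below $1-2\epsilon$ and to $1$ above $1-\epsilon$. For loops whose holonomy has finite order, put
\[
\tilde w_v=\varphi\bigl(\nu_\gamma(B_R(v))\bigr),\qquad\chi=\varphi\Bigl(\sum_v\tilde w_v\Bigr),\qquad w=\tilde w\Big/\sum_v\tilde w_v .
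\]
On the other loops put $\chi=0$. The function $\chi$ is basic, and $1-\chi$ and $d\chi$ vanish at concentrated loops.

Near $\supp\chi$, the probability measure $w$ is rotation invariant, $G$-equivariant, and fixed by the holonomy. Its derivatives are bounded independently of $N$. Its support has diameter at most $2R$, because two balls of mass greater than $1/2$ intersect. Let $O$ be the $R$-neighborhood of $\supp w$. This set is fixed by the holonomy, so the loop spends time at most $2\epsilon$ of $[0,1]$ outside $O$.

Let $M=[0,\sqrt N]$ with coordinate $r$, or its product with a compact interval. A superconnection is \emph{admissible} if $\bA=rD+\mathsf A$ and $\zeta=-r^2+\zeta'$, subject to three conditions.
\begin{itemize}
\item[(a)] $D$ is a matrix of functions with values in $M_k(A^+)\otimes\Cl$, vanishing for $x^{-1}x'\notin S_0$. Both $D(x,x')$ and $(D^2+1)(x,x')$ have norm at most $K\fm(x^{-1}x')$. For $x\in O$, the latter has norm at most $\fm(x^{-1}x')$.
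\item[(b)] $\mathsf A$ is a diagonal matrix of scalar one-forms and $\zeta'$ is a scalar two-form, both expressed in the $dw_v$.
\item[(c)] $D$, $\mathsf A$ and $\zeta'$ do not involve $r$, and depend on the loop only through $w$. On the cells that contribute, their coefficients and first derivatives are bounded independently of $N$.
\end{itemize}
We evaluate such a superconnection on forms supported in $\supp\chi$. If it does not depend on the loop, we take $O=G$ and allow all forms. The basic example is $D=J$, $\mathsf A=0$, $\zeta'=0$.

A sequence of invariant forms, indexed by $N$, is \emph{moderate} if their degrees are bounded and their coefficients on short cells are $e^{o(N)}$. We write $\approx$ for equality up to $O(e^{-cN})$ with some $c>0$.

\begin{lemma}\label{lem:est}
Let $\eta$ be moderate. Let $\vartheta$ be an invariant one-form with $\vartheta(X)\ge0$ and $\|N^{-1}d\vartheta\|_{1/3}^{1/3}\le3\epsilon^2N$ on short cells. Put $\alpha=\eta\,e^{d_X\vartheta}$. For an admissible superconnection the following hold uniformly.
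\begin{enumerate}
\item For $r^2\le T$, we have $\Rem(\alpha)\approx0$ and $C_N(e^\zeta\alpha)\approx0$.
\item For $r^2\le T$, we have $\Ch(\alpha)\approx0$ if $\vartheta(X)\ge N$ wherever $\eta\ne0$.
\item For $T\le r^2\le N$, we have $\Ch(\alpha)\approx0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $e^{d_X\vartheta}=e^{-\vartheta(X)}e^{d\vartheta}$. A coefficient of $e^{d\vartheta}$ in degree $l$ is the Pfaffian of a principal submatrix. Its square is at most the product of the $l$ largest singular values. By the inequality of arithmetic and geometric means and $(a/l)^l\le e^{a/e}$, the coefficient is at most
\[
N^{l/2}(3\epsilon^2N/l)^{3l/2}\le(\epsilon\sqrt N)^l\,e^{2\epsilon N}.
\]

Expand each $L_i$ into $rD$, $ds_i\,r^2(D^2+1)$, and the remaining terms. Each remaining term contains a differential of $M$, a differential of $\Omega$, or some $dw_v$. So a nonzero product contains at most $2+q+|B_{2R}|$ of them. Their positions and sizes contribute a factor polynomial in $N$. The same is true of the factor $L^2$ in $\Sigma_N$, which is supported on steps in $S$.

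A factor $rD$ in position $i$ needs $ds_i$ from elsewhere. With a bounded number of exceptions this comes from $e^{d\vartheta}$, at the cost $\epsilon\sqrt N$. Since $\phi$ is tempered, the trace of a product along a short cell is at most $e^{o(N)}$ times the product of the norms. As $r\le\sqrt N$, a step $g$ therefore has weight at most $K(\epsilon N+r^2)\fm(g)$. Summing over cells and integrating gives
\[
|C_n(e^\zeta\alpha)|\le e^{2\epsilon N+o(N)-r^2}\,\sup_{\eta\ne0}e^{-\vartheta(X)}\,\frac{(K(\epsilon N+r^2))^n}{n!},
\]
and the same bound with $n=N$ for $\Rem(\alpha)$. For $r^2\le T$ we have $K(\epsilon N+r^2)\le N/10$. Now (1) follows from $(N/10)^N/N!\le(e/10)^N$, and (2) follows by summing over $n$.

For (3), a step starting in $O$ has weight at most $(\epsilon KN+r^2)\fm(g)$, and any other step has at most $K$ times this weight. Suppose that the steps starting outside $O$ form a given set of $l$ indices. The intervals $[s_{i-1},s_i]$ preceding them, where $s_0=0$, have total length at most $2\epsilon$. The gaps of a uniform point of $\Delta^n$ are exchangeable, so this confines the point to a set of volume at most $\binom nl(2\epsilon)^l/n!$. Summing over the index sets gives the factor
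\[
\sum_l\binom nl^2(2\epsilon K)^l\le(1+\sqrt{2\epsilon K})^{2n}.
\]
Hence $|\Ch(\alpha)|\le\exp(-r^2/2+N/(100K)+o(N))$, by the choice of $\epsilon$. It remains to note that $T/2=N/(40K)$.
\end{proof}

Put $\cI(\alpha)=\int_0^{\sqrt T}\Ch(\alpha)$, the integral being over $r$.

\begin{lemma}\label{lem:hom}
Let $\eta$ and $\vartheta$ be as in Lemma~\ref{lem:est}.
\begin{enumerate}
\item We have $\cI(d_X\eta\cdot e^{d_X\vartheta})\approx0$.
\item Suppose that $d_X\eta$ is moderate and vanishes where $\vartheta(X)<N$. Then the values of $\cI(\eta\,e^{d_X\vartheta})$ at the two ends of an admissible one-parameter family agree up to $\approx$.
\end{enumerate}
\end{lemma}

\begin{proof}
Integrate Lemma~\ref{lem:stokes} over $[0,\sqrt T]$, or over its product with the parameter interval. The boundary $r=0$ contributes nothing, since all factors are scalar there. The boundary $r=\sqrt T$, the remainder, and in case (2) the term $\Ch(d_X\eta\cdot e^{d_X\vartheta})$ are covered by Lemma~\ref{lem:est}.
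\end{proof}

\subsection{The localized Chern character}

In this subsection $\bA=rJ$ and $\zeta=-r^2$, and $\alpha$ is a cocycle for $H_*(G;FG)$. It is evaluated at the holonomy of the loop. Only finitely many of its values enter $W_w(\alpha)$, so this form is moderate \emph{whatever the growth of $\alpha$}.

We need to compare $(\theta,\chi,w)$ with other triples $(\theta',\chi',w')$ of the following kind. The form $\theta'$ is invariant and moderate, with $\theta'(X)\ge0$ and $\|N^{-1}d\theta'\|_{1/3}^{1/3}\le2\epsilon^2N$. The function $\chi'$ is basic, and $1-\chi'$ and $d\chi'$ are bounded and vanish where $\theta'(X)<N$. The probability measure $w'$ is defined near $\supp\chi'$, and is rotation invariant and $G$-equivariant.

\begin{lemma}\label{lem:compare}
Suppose that $W_{w'}(\alpha)$ is moderate on $\supp\chi'$, and that $W_{(1-a)w+aw'}(\alpha)$ is moderate on $\{0\le a\le1\}\times\supp(\chi\chi')$. Then
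\[
\cI\bigl(\chi W_w(\alpha)e^{d_X\theta}\bigr)\approx\cI\bigl(\chi'W_{w'}(\alpha)e^{d_X\theta'}\bigr).
\]
\end{lemma}

\begin{proof}
We have $e^{d_X(\theta+\theta')}-e^{d_X\theta}=\int_0^1d_X\theta'\,e^{d_X(\theta+a\theta')}\,da$. Apply Lemma~\ref{lem:hom}(1) to $\eta=\chi W_w(\alpha)\theta'$, and Lemma~\ref{lem:est}(2) to the resulting term with $d\chi$. This shows that $\theta$ may be replaced by $\theta+\theta'$ on the left. The same argument applies on the right.

By Lemma~\ref{lem:est}(2), we may then replace both $\chi$ and $\chi'$ by $\chi\chi'$. Integration over $a$ shows that $W_{w'}(\alpha)-W_w(\alpha)$ is the differential of a moderate basic form on $\supp(\chi\chi')$. One more application of the same two lemmas finishes the proof.
\end{proof}

\begin{theorem}\label{thm:ch}
For every tempered cyclic cocycle $\phi$, the formula
\[
\langle\alpha,\ch_\phi(y)\rangle=\lim_{N\to\infty}\cI\bigl(\chi W_w(\alpha)e^{d_X\theta}\bigr)
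\]
defines a homomorphism $\ch_\phi\colon K_*(A)\to H_*(G;FG)$, linear in $\phi$ and independent of all choices. It has the following properties.
\begin{enumerate}
\item $\langle1,\ch_\phi(y)\rangle=\langle\phi,y\rangle$.
\item For fixed $y$, the classes $\ch_\phi(y)$ lie in a finite dimensional subspace independent of $\phi$. The component at a conjugacy class depends only on the restriction of $\phi$ to that class.
\item For $A=\ell_1(G)$ and $\phi(a)=\sum_ga_g$, the map $\ch_\phi$ is natural for group homomorphisms.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Convergence.} In the expression for $N+1$, drop the top term by Lemma~\ref{lem:est}(1) and shorten the range of $r$ by Lemma~\ref{lem:est}(3). Then replace $\theta_{N+1}$ by $\theta_N$ using Lemma~\ref{lem:compare}. Consecutive terms thus differ by $O(e^{-cN})$, and the limit exists. It vanishes on coboundaries, by Lemma~\ref{lem:hom}(1) for $\eta=\chi W_w(\alpha')$ and Lemma~\ref{lem:est}(2).

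Each term of the sequence is a linear combination of the values $\alpha(z;e,v_1,\dots,v_k)$ with $z,v_j\in B_{2R}(e)$ and $k<|B_{2R}|$. These functionals span a finite dimensional space, so the limit is such a combination too. It is a finite chain which kills coboundaries, that is, a cycle. Since $R$ does not depend on $\phi$, we obtain the first part of (2). The second part holds because $\tr$ is applied in the degree given by the holonomy.

\emph{Independence of choices.} Let $(\theta',\chi',w')$ be constructed from a larger $S$ and a smaller $\epsilon$. A loop in $\supp(\chi\chi')$ spends more than half of its time in $O$, and more than half in the corresponding set $O'$. So $\supp w$ and $\supp w'$ are at bounded distance. Only finitely many values of $\alpha$ occur, and Lemma~\ref{lem:compare} applies. Any two choices can be compared with a third in this way. The difference between their values of $T$ is negligible by Lemma~\ref{lem:est}(3), used with the larger $K$.

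If $J'$ is supported in $S_0$ and is close to $J$, the segment from $J$ to $J'$ is admissible. By Lemma~\ref{lem:hom}(2), the limit is therefore constant along piecewise linear paths of representatives. It is additive under direct sums, and scalar blocks contribute zero. So we have a homomorphism on $K_*(A)$.

For (1), use Lemma~\ref{lem:compare} with $\theta'=0$, $\chi'=1$ and $W_{w'}(1)=1$, and then \eqref{eq:unit}. For (3), let $f\colon\Gamma\to G$ be a homomorphism and let $J$ be a representative over $\Gamma$. By multilinearity, the expression for $f_*J$ equals the expression for $J$ with all forms pulled back along $f$. Construct the triple for $f_*J$ using a set containing $f(S)$ and a smaller $\epsilon$. Its pullback is compared with the triple for $J$ exactly as above, after pushing $w$ forward to $G$.
\end{proof}

\begin{corollary}\label{cor:bass}
For each $y\in K_*(A)$ there are finitely many conjugacy classes of torsion elements such that $\langle\phi,y\rangle=0$ for every tempered cyclic cocycle $\phi$ vanishing on them.
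\end{corollary}

For $A=\ell_1(G)$ and $q=0$, this is the theorem of \cite{O2}.

\subsection{Action of group cohomology}

Let $\phi$ be supported on one conjugacy class of torsion elements, and let $\alpha$ be a tempered $k$-cocycle. Let $U\subset\C[G]$ be the augmentation ideal, and let $P_z$ be the average of the left translations by $\langle z\rangle$. For $\mathsf u_j\in U$, the number
\[
\bar\alpha_z(\mathsf u_1\wedge\dots\wedge\mathsf u_k)=\sum_\pi\operatorname{sgn}(\pi)\,\alpha(z;v,P_z\mathsf u_{\pi(1)},\dots,P_z\mathsf u_{\pi(k)})
\]
does not depend on $v$. On $\bigwedge U\otimes\Omega$, let an element $a\in\Omega$ of degree $g$ commute with $\mathsf u\in U$ up to translating it by $g$. Put $d'\mathsf u=0$ and $d'a=da+(\delta_e-\delta_g)a$. Since $P_zz=P_z$, the functional sending $\mathsf u\,a$ to $\bar\alpha_z(\mathsf u)\int a$, for $\mathsf u\in\bigwedge^kU$ and $a$ of degree $z$, is a closed graded trace.

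Its character is a tempered cyclic $(q+k)$-cocycle, the product of $\phi$ with the cyclic cocycle on $\C[G]$ given by $\alpha$. For the canonical trace on $\C[G]$ it is a multiple of Connes' cocycle for $\alpha$. We denote it by $\phi\lhd\alpha$, with a sign depending only on the degrees, chosen to make the next formula hold.

\begin{proposition}\label{prop:cup}
We have $\langle\alpha,\ch_\phi(y)\rangle=\langle\phi\lhd\alpha,y\rangle$.
\end{proposition}

\begin{proof}
Only loops whose holonomy has a fixed order $o$ contribute. On these we take $\theta'=0$, $\chi'=1$ and $w'=\nu_\gamma$. On a short cell, $\supp\nu_\gamma$ lies within distance $oN$ of $x_0$. So the forms in Lemma~\ref{lem:compare} are moderate, and the left side equals $\lim\cI(W_\nu(\alpha))$.

Put $\mathsf u_i=\delta_{x_{i-1}}-\delta_{x_i}$. Then $\partial_i\nu_\gamma=P_z\mathsf u_i$, so
\[
W_\nu(\alpha)=\sum_{i_1<\dots<i_k}\bar\alpha_z(\mathsf u_{i_1}\wedge\dots\wedge\mathsf u_{i_k})\,ds_{i_1}\cdots ds_{i_k}.
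\]
Passing from $d$ to $d'$ multiplies $L_i$ by the even element $1+ds_i\,\mathsf u_i$. Hence $\Ch(W_\nu(\alpha))$ equals, up to a sign depending only on the degrees, the form $\Ch(1)$ for the new trace. Now use \eqref{eq:unit}.
\end{proof}

\section{Monodromy under twisting}

\begin{theorem}\label{thm:main}
Let $G$ be a discrete group, $\omega_0$ a real $2$-cocycle on $G$, and $A$ a $G$-graded Banach algebra. Let $\phi$ be a tempered cyclic cocycle supported on torsion elements, and let $y_t\in K_*(A_t)$ be a continuous family over an interval containing $0$. Then
\[
\ch_{\phi^{(t)}}(y_t)=e^{it[\omega_0]}\cap\ch_\phi(y_0).
\]
In particular, the pairing is the polynomial
\[
\langle\phi^{(t)},y_t\rangle=\sum_k\frac{(it)^k}{k!}\langle[\omega_0]^k,\ch_\phi(y_0)\rangle ,
\]
whose degree is bounded in terms of $y_0$ alone. Tempered cocycles on $A_t$ supported on elements of infinite order pair to zero with $y_t$.
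\end{theorem}

\begin{proof}
The last assertion is Corollary~\ref{cor:bass} for $A_t$, and the second follows from the first by Theorem~\ref{thm:ch}. For the first, we show that $e^{-it[\omega_0]}\cap\ch_{\phi^{(t)}}(y_t)$ is locally constant. Twisting is additive in $t$, so it suffices to work near $0$.

Choose $J$ representing $y_\tau$ for all small $\tau$, and make the choices of Section~\ref{sec:est} for $\tau=0$. Take $t$ so small that $\|(J*_\tau J+1)_g\|<\fm(g)$ for $g\in S$ and $|\tau|\le|t|$. Then the same triple $(\theta,\chi,w)$ serves for all these algebras $A_\tau$. For a closed basic moderate form $\eta$, write $\cI_\tau(D;\eta)$ for $\cI(\chi\eta\,e^{d_X\theta})$ formed over $(A_\tau,\phi^{(\tau)})$, with $\bA=rD$ and $\zeta=-r^2$.

\emph{Cutting off.} Let $\psi$ be the diagonal matrix with entries $\psi(x)=w(B_{3R+1}(x))$. It equals $1$ on $O$ and at the neighbors of $O$. So for $D_\lambda=(1-\lambda+\lambda\psi)J$, the rows of $D_\lambda^2$ indexed by $O$ are those of $J*_\tau J$. The family $D_\lambda$, $0\le\lambda\le1$, is therefore admissible. Lemma~\ref{lem:hom}(2) gives
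\begin{equation}\label{eq:cut}
\cI_\tau(J;\eta)\approx\cI_\tau(\psi J;\eta).
\end{equation}

\emph{Change of gauge.} For a matrix $B$ over $\Omega_\tau$, define a matrix over $\Omega$ by
\[
\pi_\tau(B)(x,x')=e^{i\tau\omega(w,x,x')}B(x,x').
\]
By \eqref{eq:coc}, $\pi_\tau$ is multiplicative. Since the holonomy fixes $w$, \eqref{eq:xi} shows that applying $\pi_\tau$ and then $\tr$ to a product along a cell gives the trace for $\phi^{(\tau)}$.

Let $\mathsf a$ be the diagonal matrix with entries $\mathsf a(x)=\sum_{u,v}\omega(u,v,x)\,w_u\,dw_v$. The cocycle identity gives
\[
d\,\omega(w,x,x')=\mathsf a(x)-\mathsf a(x'),\qquad d\mathsf a(x)=W_w(\omega)\quad\text{for all }x.
\]
Consider the family over the \emph{untwisted} algebra, with $\tau$ running from $0$ to $t$,
\[
\bA=r\,\pi_\tau(\psi J)-i\tau\mathsf a,\qquad\zeta=-r^2-i\tau W_w(\omega).
\]
Conditions (a) and (b) hold because $\pi_\tau$ is multiplicative and preserves norms. For (c), note that the off-diagonal entries of $L$ and $L^2$ in row $x$ vanish unless $x$ is within $3R+1$ of $\supp w$. Thus a contributing cell either has all its vertices within $3R+2$ of $\supp w$, or is constant, with its vertex in $O$. Only finitely many values of $\omega_0$ occur, and the family is admissible.

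For fixed $\tau$, the two identities for $\mathsf a$ give
\[
\bF-\zeta=\pi_\tau\bigl(d(r\psi J)+r^2(\psi J)*_\tau(\psi J)+r^2\bigr).
\]
The term $-i\tau\mathsf a$ of $L_i$ contributes nothing, since it is diagonal and then no factor contains $ds_i$. So the value of $\cI(\chi\eta\,e^{d_X\theta})$ at $\tau$ is exactly $\cI_\tau(\psi J;e^{-i\tau W_w(\omega)}\eta)$. Lemma~\ref{lem:hom}(2) and \eqref{eq:cut} now give
\[
\cI_t\bigl(J;e^{-itW_w(\omega)}\eta\bigr)\approx\cI_0(J;\eta).
\]
Take $\eta=W_w(\alpha)$ for a cocycle $\alpha$, and let $N\to\infty$. As $W_w$ is multiplicative on cocycles, we obtain
\[
\langle e^{-it[\omega_0]}\alpha,\ch_{\phi^{(t)}}(y_t)\rangle=\langle\alpha,\ch_\phi(y_0)\rangle .\qedhere
\]
\end{proof}

Combining this with Proposition~\ref{prop:cup} gives the formula in the shape it has in \cite{CY}.

\begin{corollary}
Suppose in addition that $\omega_0$ is tempered, and that $\phi$ is supported on one conjugacy class. Then $\langle\phi\lhd\omega_0^k,y_0\rangle=0$ for all large $k$, and
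\[
\langle\phi^{(t)},y_t\rangle=\sum_k\frac{(it)^k}{k!}\langle\phi\lhd\omega_0^k,y_0\rangle .
\]
\end{corollary}

\section{$K$-theory of group algebras}

Take $A=\ell_1(G)$, and write $\ch$ for the map in Theorem~\ref{thm:ch}(3). On the image of assembly it is the topological Chern character, up to a constant in each degree. This makes Theorem~\ref{thm:main} explicit for those classes, and has the following consequence.

\begin{theorem}
For every countable group $G$, the Bost assembly map $\mu\colon K_*^G(\underline EG)\to K_*(\ell_1(G))$ is rationally injective.
\end{theorem}

\begin{proof}
By L\"uck's theorem \cite{Lu}, $K_*^G(\underline EG)\otimes\C$ is the direct sum of the spaces
\[
K_*(BC_G(z))\otimes\C\simeq H_*(C_G(z);\C)
\]
over the conjugacy classes of torsion elements $z$. An element $x$ of this summand is the image of $x\otimes[z]$ under the multiplication $C_G(z)\times\langle z\rangle\to G$. Here $[z]\in K_0(\C[\langle z\rangle])\otimes\C$ is the class whose Hattori--Stallings trace is $z$. It is enough to show that $\ch\circ\mu$ sends $x\in H_k(C_G(z);\C)$ to $c_kx$, for constants $c_k\ne0$.

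By Thom's theorem, rational homology is spanned by the images of fundamental classes of closed oriented manifolds. By strict hyperbolization \cite{CD}, these may be taken aspherical with hyperbolic fundamental group $\Gamma$. Both $\mu$ \cite{BEL} and $\ch$ are natural, so we may assume that $G=\Gamma\times\langle z\rangle$ and $x\in H_k(\Gamma;\C)$.

The cohomology classes of $\Gamma$ have bounded representatives in degrees at least two \cite{Min}, and representatives of linear growth in lower degrees. So Proposition~\ref{prop:cup} applies to all of them. It shows that $\ch(\mu(x)\otimes[z])$ lies in the summand of $z$. Its value on $\alpha\in H^l(\Gamma;\C)$ is a fixed nonzero multiple of the pairing of $\mu(x)$ with Connes' cocycle for $\alpha$. By the higher index theorem \cite{CM}, used in odd degrees after crossing with a circle, that pairing is $\langle\alpha,x\rangle$ times a nonzero constant depending only on $l$.
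\end{proof}

\begin{remark}\label{rem:reduced}
Theorem~\ref{thm:main} has no analogue on $K_*(C^*_r(G))$ for arbitrary groups. In \cite{O3} there is a group $G\supset\Z^2$ with a class $[\omega_0]$ that takes the value $1$ on the torus, such that the rank zero Bott class of $\Z^2$ vanishes in $K_0(C^*_r(G))$. The Bott class comes from $\ell_1(\Z^2)$, and its continuation has canonical trace $\pm t/2\pi$ \cite{Ell}. The zero class has the continuation with trace $0$. So the polynomial is not determined by the image of $y_0$ in $K_0(C^*_r(G))$.
\end{remark}

\end{document}
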